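\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\bz}{\mathbf z}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\td}{tr.deg}

\title{On the Values of Painlev\'e Transcendents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an Ax--Schanuel theorem for the dependence of the solutions of $P_I$, $P_{II}$ and $P_{IV}$ on their initial conditions, for all parameters and any finite set of times. It follows that, apart from the Riccati solutions and countably many others, the values of a solution and its derivative at $n$ distinct algebraic points generate a field of transcendence degree at least $2n-1$.
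\end{abstract}

\section{Introduction}

Three of the six Painlev\'e families have all their solutions meromorphic in the complex plane:
\[
\begin{array}{ll}\medskip
P_I: & y''=6y^2+t\\ \medskip
P_{II}(\alpha): & y''=2y^3+ty+\alpha\\
P_{IV}(\alpha,\beta): & y''=\frac{(y')^2}{2y}+\frac32y^3+4ty^2+2(t^2-\alpha)y+\frac\beta y .
\end{array}
\]
Painlev\'e maintained that the general solution of such an equation is an essentially transcendental function of its two constants of integration. The known theorems to this effect treat $t$ as a variable. They include irreducibility with respect to classical functions \cite{Ni,Um,NO,UW}, the computation of the Galois groupoid of $P_I$ \cite{Ca}, and the work on algebraic relations between different solutions \cite{NP,Na,FN,EN}. They leave open what happens at prescribed times. Could $y(2)$, for instance, be an algebraic function of $y(0),y'(0),y(1),y'(1)$? Could it be one along some one-parameter family of solutions?

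For special families the answer is yes. The solutions of the Riccati equation $y'=-y^2-t/2$ satisfy $P_{II}(-1/2)$, and their values at two given times are related by a M\"obius transformation. We shall prove that Riccati families are the only source of unexpected relations.

Fix one of the three equations, with arbitrary complex parameters. Let $M_\tau$ be Okamoto's surface of initial conditions at time $\tau$. It is an algebraic surface, made of the phase plane and some lines which record poles. The solutions form a complex surface $\Lambda$, and evaluation at $\tau$ is a biholomorphism $\ev_\tau:\Lambda\to M_\tau$. The Riccati solutions fill the compact curves of $\Lambda$.

\begin{thm}\label{main}
Let $\tau_1,\dots,\tau_n$ be distinct complex numbers, and let
\[\Phi=(\ev_{\tau_1},\dots,\ev_{\tau_n}):\Lambda\longrightarrow M_{\tau_1}\times\dots\times M_{\tau_n}.\]
Let $U\subset\Lambda$ be an irreducible locally closed analytic set of positive dimension, not contained in a compact curve. Then
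\[\dim\overline{\Phi(U)}^{\,\mathrm{Zar}}=2n-2+\dim U\quad\text{if }\dim U=2,\qquad
\dim\overline{\Phi(U)}^{\,\mathrm{Zar}}\ \ge\ 2n-2+\dim U\quad\text{if }\dim U=1 .\]
\end{thm}

Thus, away from the Riccati solutions, $\Phi(\Lambda)$ meets no algebraic variety in more than the expected dimension. The irreducibility theorem says that only Riccati curves remain algebraic under the flow for all time. The case $n=2$ shows that two instants suffice: any other algebraic curve in $M_{\tau_1}$ is carried to a non-algebraic curve in $M_{\tau_2}$, for every $\tau_2\ne\tau_1$.

The theorem also gives results about numbers. Let $k\subset\C$ be a countable algebraically closed field containing the parameters. Call a point \emph{regular} for $y$ if it is not a pole of $y$ and, in the case of $P_{IV}$, not a zero.

\begin{cor}\label{LW}
All but countably many non-Riccati solutions $y$ have the following property: for all $n$ and all distinct regular points $\tau_1,\dots,\tau_n\in k$,
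\[\td_k k\big(y(\tau_1),y'(\tau_1),\dots,y(\tau_n),y'(\tau_n)\big)\ge 2n-1 .\]
Outside a countable union of analytic curves in $\Lambda$, the transcendence degree is $2n$.
\end{cor}

This is an analogue of the Lindemann--Weierstrass theorem. For example, all but countably many solutions of $P_I$ take an algebraic value at no more than one algebraic point. The bound is sharp, as the solutions with $y(0)=1$ show. We also obtain part of the analogue of Schanuel's conjecture.

\begin{cor}\label{Sch}
For almost every solution $y$, and all distinct regular points $t_1,\dots,t_n\in\C$ with $\td_kk(t_1,\dots,t_n)\le1$, we have $\td_kk\big(t_i,y(t_i),y'(t_i):i\le n\big)\ge2n$.
\end{cor}

The Ax--Schanuel theorem of \cite{BCFN} concerns connections with a finite dimensional structure group, and \cite{PT} treats the Riemann--Hilbert correspondence in rank one. Neither applies to $\Phi$, for which the only evident differential relation is the preservation of area. Our proof follows $U$ to infinity, where the equation is a perturbation of an elliptic flow and a finite dimensional structure appears formally. The scaling is Boutroux's \cite{Bo}, in the geometric form of \cite{DJ,Ch}. Holonomy at infinity was studied for $P_{VI}$ in \cite{BGK}, and asymptotic first integrals of $P_I$ are used in \cite{CCH}. We combine these ideas with Ax's argument on closed forms \cite{Ax,Ax2}, carried out over $\C((x))$, and with the obstruction to moving an elliptic curve familiar from Serre's example and Ueda's theory \cite{Ue}. The passage from a functional theorem to generic numerical statements is in the spirit of \cite{BKW}.

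Section 2 collects what we need from formal geometry. Section 3 describes the three phase spaces. In Section 4 we construct formal first integrals at infinity and reduce the theorem to a formal statement. That statement (Proposition \ref{formal}) and the results above are proved in Section 5.

\section{Preliminaries}

Products and powers of vectors are taken coordinatewise, $\one=(1,\dots,1)$, and $\overline W$ is the complex conjugate of a subspace $W\subset\C^n$. We write $R=\C[[x]]$, $K=\C((x))$, and $\val$ for the valuation. To \emph{extend} $K$ is to replace $x$ by a root of $x$. Every finite extension arises in this way.

\begin{fct}[\cite{BGR,Co,BLR}]\label{rigid}
Let $\fX$ be the $x$-adic completion of a smooth $R$-scheme of finite type, and $\fX_K$ its rigid analytic generic fibre.
\begin{enumerate}
\item Closed analytic subsets of $\fX_K$ satisfy the descending chain condition. If $Z$ is a reduced irreducible one, of dimension $d$, its meromorphic functions form a field, and its completed local rings are reduced of pure dimension $d$.
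\item Let $\mathcal Z\subset\fX$ be the $R$-flat closure of $Z$, and $Y$ an irreducible component of its special fibre $\mathcal Z_0$. After extending $K$, there are a smooth irreducible affine variety $Y^\circ$ over $\C$ and an $R$-morphism $\operatorname{Spf}\cO(Y^\circ)[[x]]\to\mathcal Z$ whose reduction dominates $Y$ and whose generic fibre is open in the normalization of $Z$.
\end{enumerate}
\end{fct}

Part 2 follows from the reduced fibre theorem, since a smooth affine formal $R$-scheme is a trivial deformation of its special fibre.

By a \emph{formal manifold} we mean a connected complex manifold $N$ with the sheaf $\cO_N[[x]]$.

\begin{fct}[\cite{BS}, Chapter VI]\label{gcd}
The sheaf $\cO_N[[x]]$ is coherent and its stalks are Noetherian. They are therefore regular and factorial.
\end{fct}

So the local generators of a nonzero coherent ideal have a greatest common divisor, which defines a Cartier divisor. After removing the largest power of $x$ we get a divisor $D$ flat over $R$, which we call the \emph{flat divisor} of the ideal. Its reduction $D_0$ is a divisor on $N$, contained in the zero set of the reduction of the ideal.

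\begin{fct}\label{alb}
Let $Y^\circ$ be a smooth irreducible variety with a morphism to an abelian variety, and let $B$ be the smallest abelian subvariety having a translate that contains the image. Then $H_1(Y^\circ,\mathbb Q)$ maps onto $H_1(B,\mathbb Q)$.
\end{fct}

Indeed, the map factors through the Albanese variety of a smooth compactification.

\section{The phase spaces of the Painlev\'e equations}

We insert a parameter $\e$ in Okamoto's construction \cite{Ok,MMT}. In each case $H$ is a polynomial in $Q,P,a,\e$, and $v$ is the vector field
\[Q'=\partial_PH,\qquad P'=-\partial_QH,\qquad a'=\e,\qquad \e'=0 .\]
For $\e=1$ and $a=t$, the function $y=Q$ satisfies the Painlev\'e equation. We glue to the space of $(Q,P,a,\e)$ one or more \emph{pole charts} with coordinates $(z,u,a,\e)$, along $z\neq0$. The result is a smooth variety $\X$, smooth over the $(a,\e)$-plane. We also assign weights. That of $\e$ is called $\nu$, and in every case $z$ has weight $-1$, $a$ has weight $\nu-1$, and $u$ and $H$ have weight $h=\nu+1$.

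\subsection{The first Painlev\'e equation}
Here $H=\frac12P^2-2Q^3-aQ$, the weights of $Q,P$ are $2,3$, and $\nu=5$. The pole chart is the open set $G\ne0$, where
\[Q=z^{-2}G^{-1},\qquad P=z^{-3}G^{-1},\qquad G=4+32az^4-64\e z^5+uz^6 .\]
One finds $z'=1-6/G-az^4G$ and $G'=-3(G-4)/z+2az^3G^2$, so $u'$ is regular. On $z=\e=0$ we have $H=u/128$.

\subsection{The second Painlev\'e equation}
Here $H=\frac12P^2-(Q^2+\frac a2)P-\e\kappa Q$ with $\kappa=\alpha+\frac12$, the weights of $Q,P$ are $1,2$, and $\nu=3$. The pole charts are
\[Q=1/z,\quad P=-z(\e\kappa+zu);\qquad\qquad Q=1/z,\quad P-2Q^2-a=z(\e(\kappa-1)+zu).\]
In both, $H=u$ on $z=\e=0$.

\subsection{The fourth Painlev\'e equation}
Here $H=2QP^2-(Q^2+2aQ+2\e\kappa)P+\e\mu Q$, where $\alpha=2\mu-\kappa+1$ and $\beta=-2\kappa^2$. Both $Q$ and $P$ have weight $1$, and $\nu=2$. The pole charts are
\begin{gather*}
Q=1/z,\quad P=z(\e\mu+zu);\qquad\qquad P=1/z,\quad Q=z(\e\kappa+zu);\\
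Q=1/z,\quad 2P-Q-2a=z\big(2\e(\kappa-\mu-1)+zu\big).
\end{gather*}
On $z=\e=0$, the function $H$ equals $-u$, $2u$ and $u/2$ respectively.

\subsection{Conclusion}
The fibre of $\X$ over $(a,\e)=(\tau,1)$ is $M_\tau$.

\begin{fct}[\cite{Ok,GLS,Sa,ST}]\label{okamoto}
The field $v$ is complete on $\{\e=1\}$, so its flow gives biholomorphisms between the $M_\tau$. The compact curves in $M_\tau$ are finitely many rational curves, and the solutions through them are the Riccati solutions.
\end{fct}

The second sentence serves only to identify the exceptions in Theorem \ref{main}. The following properties are read off from the charts.
\begin{enumerate}
\item The field $v$ is regular on $\X$. The weights define an action of $\C^*$, for which $v$ has weight $1$. An element $\delta$ maps $M_\tau$ onto the fibre over $(\tau\delta^{\nu-1},\delta^\nu)$, and turns the flow for time $t$ into the flow for time $t/\delta$.
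\item The function $H$ is regular and $v$-invariant on $\{\e=0\}$. In each chart it extends, independently of $\e$ in the pole charts, to a homogeneous regular function near $\{\e=0\}$. We call these extensions \emph{local energies}. They agree modulo $\e$.
\item The curve $E=\{a=\e=0,\ H=1\}$ is smooth and complete of genus one, and $v$ has no zero on it. The function $\partial_aH$, which is $-Q$, $-P/2$ or $-2QP$, has exactly one pole on $E$, of order two.
\item The curve $C=\{a=\e=H=0\}$ is compact. For every $m\in\X$, the limit of $r\cdot m$ as $r\to0$ exists and lies on $C$, because $Q,P,u,a,\e$ have positive weights.
\end{enumerate}

\begin{lem}\label{infinity}
Suppose that $\lambda_j\in\Lambda$ leaves every compact set. After passing to a subsequence, there are $\delta_j\to0$ in $\C^*$ such that the points $\delta_j\cdot\ev_\tau(\lambda_j)$ tend to $E$ and have local energy $1+O(\delta_j^{\nu-1})$, uniformly for $\tau$ in any bounded set.
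\end{lem}

\begin{proof}
Let $m_j=\ev_0(\lambda_j)$ and let $N$ be a compact neighbourhood of $C$. Let $r_j$ be the largest $r\le1$ such that $r'\cdot m_j\in N$ for $0<r'\le r$. It exists by property 4, and $r_j\to0$ since $m_j$ leaves every compact set. So $r_j\cdot m_j\in\partial N$ for large $j$, and a subsequence converges to a point with $a=\e=0$ and $H\neq0$. Rescaling, we find $\delta_j\to0$ such that $\delta_j\cdot m_j$ converges to a point of $E$ and has local energy $1$.

Patch the local energies to a smooth function near $E$. Its derivative along the flow is $O(\e)$, by property 2. Here $\e=\delta_j^\nu$, and we flow for a time $O(1/\delta_j)$. So this function and $a$ both change by $O(\delta_j^{\nu-1})$, and the trajectory stays near $E$.
\end{proof}

\section{Formal first integrals}

Let $dT$ be the holomorphic form with $dT(v)=1$ on $E$ and on the nearby level curves of $(a,H)$ in $\{\e=0\}$. Identify $\pi_1(E)$ with the period lattice $\Gamma\subset\C$ of $dT$. The curve $E$ is a compact leaf of $v$. Choose a transversal $\Sigma$ to it, away from the poles, with coordinates $a$, $b=H$ and $\e$. The holonomy maps $g_\gamma$ of $\Sigma$, for $\gamma\in\Gamma$, commute and preserve $\e$. Since $v(a)=\e$ and $v(H)=\e\,\partial_aH$,
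\[g_\gamma(a,b)=(a,b)+\e\Big(\oint_\gamma dT,\ \oint_\gamma\partial_aH\,dT\Big)+O(\e^2).\]

\begin{lem}\label{w}
There are a bidisc $\Omega$ about $(0,1)$, a constant $c_0\ne0$ and a pair $w=(w_-,w_+)$ of series in $\e^{-1}\cO(\Omega)[[\e]]$ such that $w\circ g_\gamma=w+(\gamma,\bar\gamma)$ for all $\gamma\in\Gamma$, and
\[\e w_-\equiv ab^{1/h},\qquad \e w_+\equiv c_0b^{\nu/h}\pmod{a^2,\e}.\]
\end{lem}

\begin{proof}
A primitive $h$-th root of unity $\zeta\in\C^*$ acts on $E$. It multiplies $dT$ by $\zeta^{-1}$ and $\partial_aH\,dT$ by $\zeta$. As $h\geq3$, the class of the latter form is $c[\overline{dT}]$ for some $c$. By property 3 the form is not exact, so $c\ne0$. By homogeneity, the two periods above equal $\gamma b^{-1/h}$ and $c\bar\gamma b^{1/h}$ on $a=0$.

Write $g_\gamma=\exp(\e X_\gamma)$, where $X_\gamma$ is a formal series in $\e$ of vector fields in $(a,b)$. These fields commute and are additive in $\gamma$. For a basis of $\Gamma$ they are independent at $(0,1)$ modulo $\e$, since $c\ne0$. Hence there are closed forms $dw_\pm$ with $\e X_\gamma(w_-)=\gamma$ and $\e X_\gamma(w_+)=\bar\gamma$. Their primitives satisfy the functional equation. At $a=\e=0$ we have $d(\e w_-)=b^{1/h}da$ and $d(\e w_+)=c^{-1}b^{-1/h}db$, which gives the congruences with $c_0=h/(c\nu)$.
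\end{proof}

From now on $\tau=(\tau_1,\dots,\tau_n)$ is a vector of distinct times. Let $\varrho$ be a new variable and put $\delta=\varrho^n$. Let $\X_i$ be the family of surfaces over the $\varrho$-line obtained from $\X$ by setting $(a,\e)=(\tau_i\delta^{\nu-1},\delta^\nu)$. Blow up $E$ in $\X_i$ and remove the strict transform of the fibre $\varrho=0$. Locally this adjoins $(H-1)/\varrho$, where $H$ is a local energy. We obtain a smooth family $\Y_i$ with special fibre $E\times\mathbb A^1$, whose other fibres are the surfaces $\delta\cdot M_{\tau_i}$. Let $\Y$ be the fibre product of the $\Y_i$, and $\fX$ its $\varrho$-adic completion. We regard $\fX$ over any $R$ with $\varrho$ a power of $x$. All differentials are relative to the base.

Near each point of the universal cover of $E$, following the leaves gives a projection $\pi$ from $\X$ to $\Sigma$. The restrictions of $w_\pm\circ\pi$ to $\X_i$ define multivalued formal functions $w_{i,\pm}$ on $\fX$. We now write $w=(w_-,w_+)$ for the resulting pair of $n$-vectors.

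\begin{lem}\label{coordinates}
The forms $\delta^\nu dw_{i,\pm}$ are regular on $\fX$. The universal cover of $\fX^{\mathrm{an}}$ is the formal manifold $\C^n\times\C^n$, with coordinates $\theta$ and $(s-1)/\varrho$ such that
\begin{equation}\label{ws}
w_-=\theta+\delta^{-1}\tau s,\qquad w_+=c_0\delta^{-\nu}s^\nu .
\end{equation}
The reduction of $\theta$ is a linear uniformizing coordinate on $E^n$. The covering transformations are $w\mapsto w+(\gamma,\bar\gamma)$, for $\gamma\in\Gamma^n$.
\end{lem}

\begin{proof}
The last assertion comes from Lemma \ref{w}. So the forms are single valued, and they are holomorphic sections of $\Omega^1$ on each infinitesimal neighbourhood of $E$ in $\X_i$. They are algebraic by GAGA, and pull back to regular forms on $\fX$.

The projection $\pi$ changes $a$ and the local energy by $O(\e)$. Since $\nu\ge2$, we have $a^2=O(\delta^\nu)$ on $\X_i$. Therefore
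\[\delta^\nu w_{i,-}=\tau_i\delta^{\nu-1}H^{1/h}+O(\delta^\nu),\qquad \delta^\nu w_{i,+}=c_0H^{\nu/h}+O(\delta^\nu).\]
Thus \eqref{ws} defines $s_i=H^{1/h}+O(\delta^\nu)$ and a series $\theta_i$ with no negative powers of $\delta$. A covering transformation changes $s_i$ by $O(\delta^\nu)$, and hence $\theta_i$ by $\gamma_i+O(\delta^{\nu-1})$. So on the universal cover of $E$ the function $\theta_i$ has additive periods $\gamma_i$, and is a linear coordinate. Finally, $(s_i-1)/\varrho$ reduces to $h^{-1}(H-1)/\varrho$.
\end{proof}

At an $R$-point $m$ of $\fX$, the functions $w-w(m)$ are formal coordinates on $\fX_K$. For a subspace $L\subset K^n\oplus K^n$ we write $L_m$ for the formal germ $\{w-w(m)\in L\}$. We put $\Delta=K\one\oplus K\one$. The germs $\Delta_m$ are the formal counterparts of $\Phi(\Lambda)$.

Given a closed algebraic set $V\subset\prod M_{\tau_i}$, let $\mathcal V\subset\Y$ be the closure of the family $\delta\cdot V$, $\varrho\ne0$. It defines a closed analytic subset $\mathcal V_K\subset\fX_K$ of dimension at most $\dim V$.

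\begin{prop}\label{transfer}
If $\Phi^{-1}(V)$ has a noncompact irreducible component, then, after extending $K$, there is an $R$-point $m$ with $\dim(\mathcal V_K\cap\Delta_m)\ge1$.
\end{prop}

\begin{proof}
Choose $\lambda_j$ on that component, leaving every compact set. Take $\delta_j$ as in Lemma \ref{infinity}, and $\varrho_j$ with $\varrho_j^n=\delta_j$. The points $m_j=\delta_j\cdot\Phi(\lambda_j)$ lie in the fibres of $\Y$ over $\varrho_j$. Their local energies are $1+O(\varrho_j)$, so we may assume that they converge in $\Y$. Let $\operatorname{Spec}A$ be an affine neighbourhood of the limit, $\hat A$ the $\varrho$-adic completion of $A$, and $f_l\in A$ finitely many generators of the ideal of $\mathcal V$.

Call $g\in\hat A$ \emph{negligible} if, whenever $g_N\in A$ and $g\equiv g_N\bmod\varrho^N$, we have $g_N(m_j)=O(\varrho_j^N)$. The negligible elements form an ideal which contains no power of $\varrho$.

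By \eqref{ws}, the commuting fields $D_\pm=\sum_i\partial/\partial w_{i,\pm}$ are regular on $\fX$. Put
\[F_l=\exp(\xi D_-+\eta D_+)f_l\in\hat A[[\xi,\eta]].\]
At an $R$-point $m$, this is the restriction of $f_l$ to $\Delta_m$. For each $d\geq1$, the condition
\begin{equation}\label{length}
\text{the ideal generated by the $F_l$ and $(\xi,\eta)^d$ has colength at least $d$}
\end{equation}
is the vanishing of certain minors of a matrix made of coefficients of the $F_l$ of order less than $d$. We claim that these minors are negligible. If so, they generate, for all $d$ together, a proper ideal of the affinoid algebra $\hat A[1/\varrho]$. A maximal ideal containing it gives, after extending $K$, an $R$-point $m$ at which \eqref{length} holds for every $d$. This is the required point.

To prove the claim, fix $d$. Let $w^N$ be the pair of Lemma \ref{w} truncated after $\e^N$. Below, $C$ denotes exponents independent of $N$ and $j$, and we drop the index $j$ from $\varrho$, $\delta$ and $\e$. Let $\pi_i$ be a fixed projection to $\Sigma$, defined near the limit of the $i$-th component $m_{ij}$ of $m_j$. By \eqref{ws}, the map $w^N\circ\pi_i-w^N(\pi_i(m_{ij}))$ is a holomorphic chart at $m_{ij}$ on the fibre of $\Y_i$. Its inverse $\psi_i$ is defined on a ball of radius $|\varrho|^C$ and has derivative $O(\varrho^{-C})$.

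Let $\phi_i$ be the flow from $\delta\cdot M_{\tau_1}$ to $\delta\cdot M_{\tau_i}$. By Lemma \ref{infinity}, the trajectory from $m_{1j}$ to $m_{ij}$ stays near $E$, and it has length $O(1/\delta)$. Cutting it into pieces of bounded length gives $\pi_i\circ\phi_i=g\circ\pi_1$, where $g$ is a composite of $O(1/\delta)$ holonomy maps from a fixed finite set. Each of these moves points by $O(\e)$. Each changes $w^N$ by a constant plus $O(\e^{N+1})$, uniformly on a fixed bidisc. Hence $w^N\circ g-w^N$ is a constant plus $O(\e^N)$, and so
\[\phi_i\circ\psi_1=\psi_i+O(\varrho^{N-C})\quad\text{on a ball of radius }|\varrho|^C .\]
By Cauchy's estimates, the Taylor coefficients of order less than $d$ of
\[f_l\circ(\phi_i\circ\psi_1)_i\qquad\text{and}\qquad f_l\circ(\psi_i)_i\]
differ by $O(\varrho^{N-C})$. Those of the second function are obtained by applying truncations of $D_\pm$ to $f_l$. So up to $O(\varrho^{N-C})$ they are the values at $m_j$ of truncations of the coefficients of $F_l$. The first functions all vanish on a curve through the origin, because $\Phi^{-1}(V)$ has positive dimension at $\lambda_j$. They therefore satisfy \eqref{length} exactly. As $N$ is arbitrary, the minors are negligible.
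\end{proof}

\section{On the values of Painlev\'e transcendents}

\subsection{The formal statement}

We need one elementary lemma. It expresses the fact that $E$ cannot be deformed to a compact curve when $\delta\neq0$.

\begin{lem}\label{ueda}
Let $c\ne0$ and $p\ge1$. Let $D$ be a flat effective divisor on the formal manifold $\C^2$, invariant under
\[(z,\sigma)\mapsto(z+\gamma,\ \sigma+cx^p\bar\gamma),\qquad\gamma\in\Gamma .\]
If $D_0$ contains the origin, then it has positive degree on the fibres of $(\C/\Gamma)\times\C\to\C$.
\end{lem}

\begin{proof}
Otherwise $D_0$ is a union of fibres, and it contains $\{\sigma=0\}$ with some multiplicity $e\ge1$. By Weierstrass preparation, $D$ has along $\{\sigma=0\}$ a unique equation
\[\sigma^e+a_1(z)\sigma^{e-1}+\dots+a_e(z),\qquad a_i\in x\,\cO(\C)[[x]].\]
Uniqueness and invariance give $a_1(z+\gamma)=a_1(z)-ecx^p\bar\gamma$. The coefficient of $x^p$ in $a_1$ is an entire function with $\Gamma$-periodic derivative, so it is affine. Then $\bar\gamma/\gamma$ is constant on $\Gamma\setminus\{0\}$, which is false.
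\end{proof}

\begin{prop}\label{formal}
Let $Z'\subset\fX_K$ be a closed analytic subset and $m$ an $R$-point such that $\dim(Z'\cap\Delta_m)\ge1$. Then $\dim Z'\ge2n-1$.
\end{prop}

\begin{proof}
Let $r\in\{1,2\}$ be the dimension of $Z'\cap\Delta_m$. If $r=2$, put $U=\Delta_m$. If $r=1$, extend $K$ and let $U$ be a branch of $Z'\cap\Delta_m$ parametrized by power series over $K$. Let $Z\subset Z'$ be the smallest closed analytic subset of $\fX_K$ containing $U$. It is reduced and irreducible, say of dimension $d$. No proper closed analytic subset of $Z$ contains $U$, so restriction to $U$ is defined and injective on meromorphic functions.

\medskip\noindent\emph{Step 1: $Z$ lies in a linear space of dimension at most $d+2-r$.}
Consider the forms $\sum(c_i\,dw_{i,-}+c_i'\,dw_{i,+})$ with coefficients in $K$ and $\sum c_i=\sum c'_i=0$. They make up a space $\mathcal C$ of dimension $2n-2$. They are closed, and they vanish on $U$. Let $\mathcal N\subset\mathcal C$ consist of those that vanish on the smooth locus of $Z$. Let $L\supset\Delta$ be the subspace of $K^n\oplus K^n$ annihilated by $\mathcal N$.

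Choose a maximal family $\omega_1,\dots,\omega_p$ in $\mathcal C$ that is generically independent on $Z$. These forms are independent at the generic point of $U$ and vanish on $U$, so $p\le d-r$. Any $\omega\in\mathcal C$ equals $\sum f_l\omega_l$ on $Z$, with $f_l$ meromorphic. Differentiating gives $\sum df_l\wedge\omega_l=0$, so each $df_l$ is a combination of $\omega_1,\dots,\omega_p$. Thus $f_l$ is constant on $U$, and hence $f_l\in K$. It follows that $\dim\mathcal N=2n-2-p$, and
\begin{equation}\label{dimL}
\dim L=p+2\le d+2-r .
\end{equation}
The linear functions of $w-w(m)$ corresponding to $\mathcal N$ have zero differential on each branch of the formal germ $\hat Z_m$, so they vanish there. Hence $\hat Z_m\subset L_m$. If $r=2$, then $\hat Z_m=L_m$ by \eqref{dimL}. If $r=1$, then $\hat Z_m$ is a hypersurface in $L_m$ which does not contain $\Delta_m$.

\medskip\noindent\emph{Step 2: $L$ contains the periods of the special fibre.}
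Let $\mathcal Z$ be the flat closure of $Z$, so that $\mathcal Z_0\subset(E\times\mathbb A^1)^n$. Let $B\subset E^n$ be the smallest abelian subvariety that contains the diagonal and is such that every irreducible component of $\mathcal Z_0$ projects into a translate of $B$. Let $W\subset\C^n$ be its Lie algebra. Then $\one\in W$, and
\begin{equation}\label{finite}
\text{the image of $\mathcal Z_0$ in $E^n/B$ is finite.}
\end{equation}

Let $Y$ be a component of $\mathcal Z_0$, and take $Y^\circ$ as in Fact \ref{rigid}. A form in $\mathcal N$ pulls back to zero on $\operatorname{Spf}\cO(Y^\circ)[[x]]$. Its primitive $c\cdot w_-+c'\cdot w_+$ therefore pulls back to a constant on the analytification. Continuation along a loop of $Y^\circ$ with class $\gamma\in\Gamma^n$ adds $c\cdot\gamma+c'\cdot\bar\gamma$ to this primitive. So $(\gamma,\bar\gamma)\in L$. By Fact \ref{alb}, and since $L\supset\Delta$, this holds for all $\gamma$ in the lattice $\Gamma^n\cap W$ of $W$. These vectors span $W\oplus\overline W$ over $\C$. Hence
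\[L\supset L':=(W\oplus\overline W)\otimes K .\]
If $W=\C^n$, then \eqref{dimL} gives $d\ge2n-1$, as required. We assume that $W\ne\C^n$ and derive a contradiction to \eqref{finite}.

\medskip\noindent\emph{Step 3: a piece of $L'_m$ which leaves the cosets of $B$.}
There is $l$ with $1\le l\le n$ such that $\tau\bu^l\notin W$ for some $\bu\in\overline W$. Suppose not. Taking $\bu=\one$ gives $\tau\in W$, so $\bar\tau\in\overline W$, and then $\tau\bar\tau^l\in W$ for $0\le l<n$. The $\bar\tau_i$ are distinct, so $W\supset\tau\C^n$ by Vandermonde. At most one $\tau_i$ is zero and $\one\in W$, so $W=\C^n$, contrary to assumption.

Fix a linear projection $\pr:\C^n\to W$, and put $\pr'=1-\pr$. Fix a lift of $m$ to the universal cover, and recall that $s(m)\equiv\one\bmod\varrho$. For $\bu\in\overline W$ consider the power series
\[f(\bu)=\delta^{-1}\tau\Big(\big(s(m)^\nu+\bu\big)^{1/\nu}-s(m)\Big)
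=\delta^{-1}\sum_{l\ge1}\binom{1/\nu}{l}\tau\, s(m)^{1-l\nu}\,\bu^l .\]
Let $e_l$ be the least valuation of a coefficient of the degree $l$ part of $\pr'f$. Then $e_l\ge-\val\delta$ for all $l$. No binomial coefficient vanishes, because $\nu\ge2$. So by the previous paragraph, equality holds for some $l\le n$. After extending $K$, choose $\rho\in R$ with $\val\rho=\max_l(-e_l/l)$. Then
\[\val\varrho\le\val\rho\le\val\delta .\]
The series $\pr'f(\rho\bu)$ has coefficients in $R$ and is polynomial modulo each power of $x$. Its reduction is a \emph{nonconstant} polynomial map $q:\overline W\to\ker\pr$.

Define a morphism $\Psi$ from the formal manifold $W\times\overline W$, with coordinates $(\bz,\bu)$, to $\fX^{\mathrm{an}}$ by
\[\theta=\theta(m)+\bz-\pr'f(\rho\bu),\qquad s^\nu=s(m)^\nu+\rho\bu .\]
This makes sense because $\varrho$ divides $\rho$. By \eqref{ws},
\[w_--w_-(m)=\bz+\pr f(\rho\bu),\qquad w_+-w_+(m)=c_0\delta^{-\nu}\rho\bu .\]
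So at the origin, $\Psi$ identifies $\operatorname{Spec}K[[\bz,\bu]]$ with $L'_m$. For $\gamma\in\Gamma^n\cap W$, the translation of $w$ by $(\gamma,\bar\gamma)$ is induced by the automorphism
\[\bu\mapsto\bu'=\bu+c_0^{-1}\delta^\nu\rho^{-1}\bar\gamma,\qquad
\bz\mapsto\bz+\gamma-\pr\big(f(\rho\bu')-f(\rho\bu)\big).\]
The last term is divisible by $\delta^{\nu-1}$. So these automorphisms leave $\Psi$ invariant and reduce to $(\bz,\bu)\mapsto(\bz+\gamma,\bu)$.

The reduction $\Psi_0$, followed by the projection to $E^n/B$, sends $(\bz,\bu)$ to the class of a constant minus $q(\bu)$. It takes uncountably many values as $\bu$ varies, since $\Gamma^n$ is countable. To contradict \eqref{finite} it is therefore enough to show that
\begin{equation}\label{onto}
\Psi_0^{-1}(\mathcal Z_0)\text{ projects onto }\overline W .
\end{equation}

\medskip\noindent\emph{Step 4: proof of \eqref{onto}.}
Let $\mathcal I$ be the pullback by $\Psi$ of the ideal of $\mathcal Z$. If $r=2$, then $\hat Z_m\supset L'_m$. So $\mathcal I$ vanishes at the origin, hence everywhere, and \eqref{onto} holds.

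Let $r=1$. By Step 1, $\mathcal I$ generates in $K[[\bz,\bu]]$ a proper principal ideal whose restriction to $\Delta_m$ is nonzero. The ring $K[[\bz,\bu]]$ is the completed localization, at the prime $(\bz,\bu)$, of the stalk of the structure sheaf at the origin. So by faithful flatness, the flat divisor $D$ of $\mathcal I$ (Fact \ref{gcd}) generates this same ideal. Thus $D$ passes through the $R$-point $(0,0)$ and does not contain $\Delta_m$.

The divisor $D$ is invariant under the automorphisms above, so $D_0$ descends to $B\times\overline W$. If \eqref{onto} fails, then $D_0$ misses some fibre $B\times\{\bu\}$. Its class in $H^2(B\times\overline W,\mathbb Z)=H^2(B,\mathbb Z)$ is then zero.

Now restrict to the diagonal. Define a morphism of formal manifolds $\iota:\C^2\to W\times\overline W$ by
\[\bz=z\one-\pr f(\delta\sigma\one),\qquad \bu=\delta\rho^{-1}\sigma\one .\]
Both expressions have coefficients in $R$. Along $\Psi\circ\iota$ we have
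\[w-w(m)=(z\one,\ c_0\delta^{1-\nu}\sigma\one),\]
so $\iota$ parametrizes $\Delta_m$. It is equivariant for the action $(z,\sigma)\mapsto(z+\gamma,\sigma+c_0^{-1}\delta^{\nu-1}\bar\gamma)$ of $\Gamma$. As $D$ does not contain $\Delta_m$, the pullback $\iota^*D$ is a divisor. Let $D'$ be what remains after removing the largest power of $x$ from its equation. Then $D'$ is flat and $\Gamma$-invariant, and it still passes through the $R$-point $(0,0)$.

Division by a power of $x$ does not change the equivariant line bundle. So the line bundle of $D_0'$ on $(\C/\Gamma)\times\C$ is the pullback of that of $D_0$, and it has degree zero on the fibres. This contradicts Lemma \ref{ueda}. Hence \eqref{onto} holds, and the proof is complete.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{transfer} and \ref{formal} show the following.
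\begin{equation}\label{star}
\text{If $\dim V\le2n-2$, then every irreducible component of $\Phi^{-1}(V)$ is compact.}
\end{equation}
Since $\Lambda$ is connected and noncompact, such a component is a point or a compact curve. This proves the case $\dim U=1$.

If $\dim U=2$, the Zariski closure $V$ of $\Phi(U)$ is irreducible and contains $\Phi(\Lambda)$. Choose a noncompact irreducible algebraic curve in $M_{\tau_1}$, and let $V'$ be the part of $V$ lying over it. Then $V'\ne V$, and $\Phi^{-1}(V')$ contains a closed noncompact curve. By \eqref{star}, $\dim V>\dim V'\ge2n-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{LW}]
At a regular point $\tau$, the pairs $(y,y')$ and $(Q,P)$ generate the same field over $k(\tau)$. If the first inequality fails, then $\Phi(y)$ lies on a subvariety $V$ defined over $k$, of dimension at most $2n-2$. There are countably many choices of $n$, $\tau$ and $V$. For each of them, $\Phi^{-1}(V)$ is the union of compact curves and a discrete set, by \eqref{star}. For the second assertion, take $\dim V\le2n-1$. Then $\Phi^{-1}(V)$ is a proper analytic subset of $\Lambda$, by Theorem \ref{main}.
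\end{proof}

\begin{proof}[Proof of Corollary \ref{Sch}]
If all $t_i$ lie in $k$, apply Corollary \ref{LW}. Otherwise, suppose that the inequality fails, and let $V\subset\C^{3n}$ be the locus over $k$ of $(t_i,Q(t_i),P(t_i))_{i\le n}$. It has dimension at most $2n-1$, and it dominates a curve in the space of times. Remove finitely many $k$-points from this curve to obtain a curve $T$ on which the $t_i$ are distinct and over which the fibres of $V$ have dimension at most $2n-2$.

Consider the pairs consisting of a point of $T$ and a non-Riccati solution whose values there lie on $V$. They form a locally closed analytic subset of $T\times\Lambda$. By \eqref{star} its fibres over $T$ are discrete, so it has dimension at most one, and its image in $\Lambda$ has measure zero. There are countably many $V$, and the Riccati solutions also have measure zero.
\end{proof}

We close with the limits of the method. The countable exceptional set in Corollary \ref{LW} is not described, so nothing is proved about any one named solution. We have not removed the hypothesis on the times in Corollary \ref{Sch}; this would require a study of the regime $t\to\infty$. Nor do we treat the other three families. For $P_{III}$ and $P_V$ the curve $E$ degenerates. For $P_{VI}$ one has $\nu=1$, and the nonlinearity used in Step 3 disappears. Some restriction is needed in that family, since three suitable branches of Picard's general solution give points in arithmetic progression on an elliptic curve.

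\end{document}
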